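# All entire solutions of the elliptic sine-Gordon equation with subquadratic growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Wei classified the solutions of $\Delta u=\sin u$ in $\mathbb R^2$ with $0<u<2\pi$ and finite Morse index. We remove the index hypothesis. The solutions with $0<u<2\pi$ correspond bijectively to pairs consisting of a number in $(0,2\pi)$ and a probability measure on the circle, and each is given by a Fredholm determinant. The $2n$-ended solutions correspond to measures with $n$ atoms. They are dense among all these solutions, and they are the only ones with linear energy growth. We also show that every unbounded solution with $u=o(|z|^2)$ is one-dimensional, and that this fails for $O(|z|^2)$. The main tool is an infinite hierarchy of sharp pointwise inequalities, the first of which is Modica's.

## 1. Introduction

We study $C^2$, hence real-analytic, solutions of
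$$\Delta u=\sin u\qquad\text{in }\mathbb R^2. \tag{1}$$
Subtracting $\pi$ from $u$ gives the form $-\Delta u=\sin u$ used in [LW].

Write $z=x+iy$, $D=\partial_x-i\partial_y$ and $\bar D=\partial_x+i\partial_y$, so that $D\bar D=\Delta$. Let $\mathbb D$ be the unit disc, $\mathbb T$ the unit circle, and $\mathbb B_r(p)$ the disc of radius $r$ about $p$, with $\mathbb B_r=\mathbb B_r(0)$. The energy is
$$\mathcal E(\Omega)=\int_\Omega\Big(\tfrac12|\nabla u|^2+1-\cos u\Big).$$
Let $\mathcal X$ be the set of solutions with $0\le u\le2\pi$. It is compact in $C^\infty_{\rm loc}$ by elliptic estimates. By the strong maximum principle, the elements of $\mathcal X^\circ=\mathcal X\setminus\{0,2\pi\}$ satisfy $0<u<2\pi$.

### 1.1 Previously known results

Take $\theta_1,\dots,\theta_n$ distinct modulo $\pi$, and put $\eta_j=x\cos\theta_j+y\sin\theta_j+\eta_j^0$ with $\eta_j^0\in\mathbb R$. For $J\subset\{1,\dots,n\}$ let
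$$T_J=\prod_{j\in J}e^{\eta_j}\prod_{j,l\in J,\ j<l}\tan^2\frac{\theta_j-\theta_l}{2}.$$
Let $\tau_0$ and $\tau_1$ be the sums of the $T_J$ with $|J|$ even and odd, respectively. Denote by $\mathcal U_n$ the set of the Hirota solutions
$$U_n=4\arctan(\tau_1/\tau_0).$$

The strongest classification known to me is that of Liu and Wei [LW]; see [LWWW] for a recent account of the field. They proved that every $u\in\mathcal X^\circ$ of finite Morse index lies in some $\mathcal U_n$. They also proved that $U_n$, which has $2n$ ends, is nondegenerate and has index $n(n-1)/2$.

Their classification uses inverse scattering and needs precise asymptotics at infinity. These come from the theorem of Wang and Wei [WW] that finite index implies finitely many ends and linear energy growth. Assuming only linear energy growth, Wang [Wa] proved that the blow-down limit is unique. His proof of multiplicity one assumes finite index. For all bounded solutions, Modica [Mo1] proved $|\nabla u|\le2|\sin(u/2)|$.

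### 1.2 New results

Let $A,B$ be unitary operators on a Hilbert space $\mathcal H$ with
$$B^*A=e^{i\alpha\Pi},\qquad 0<\alpha<2\pi, \tag{2}$$
where $\Pi$ is the orthogonal projection onto a unit vector $e$. Define
$$C=\begin{pmatrix}0&B\\A&0\end{pmatrix},\qquad 
\begin{pmatrix}X(z)\\Y(z)\end{pmatrix}=\exp\Big(-\frac{zC+\bar zC^*}{4}\Big)\begin{pmatrix}I\\I\end{pmatrix}.$$
We will see that $XY^{-1}$ is unitary and that $XY^{-1}-I$ is trace class. Set
$$u(z)=\alpha+2\arg\det\big(X(z)Y(z)^{-1}\big), \tag{3}$$
using the continuous argument that vanishes at $z=0$.

For a probability measure $\mu$ on $\mathbb T$, take $\mathcal H=L^2(\mu)$ and $e=1$, and let $Z$ be multiplication by $\bar\zeta$. We write $u_{\alpha,\mu}$ for the function (3) with
$$A=Ze^{i\alpha\Pi/2},\qquad B=Ze^{-i\alpha\Pi/2}. \tag{4}$$

**Theorem A.** *The map $(\alpha,\mu)\mapsto u_{\alpha,\mu}$ is a homeomorphism from $(0,2\pi)\times\operatorname{Prob}(\mathbb T)$ onto $\mathcal X^\circ$. Here measures carry the weak topology.*

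Nothing is assumed about the index, the energy or the behaviour at infinity.

There is an equivalent description by derivatives at one point. For a smooth function $u$, the equation
$$\sin\psi=\lambda\,D(u+\psi) \tag{5}$$
has a unique formal solution $\psi_u=\sum_{k\ge1}c_k[u]\lambda^k$, found by comparing powers of $\lambda$. Put $c_0[u]=u$. Then
$$c_1=Du,\qquad c_2=D^2u=u_{xx}-u_{yy}-2iu_{xy},\qquad c_3=D^3u+\tfrac16(Du)^3.$$
In general, $c_k-D^ku$ is a polynomial in $Du,\dots,D^{k-1}u$.

**Theorem B.** *For each $u\in\mathcal X$ there is a unique $\xi_u\in L^\infty(\mathbb R/2\pi\mathbb Z)$ with $0\le\xi_u\le2\pi$ and*
$$c_k[u](0)=\frac1{2\pi}\int_0^{2\pi}e^{-ikt}\xi_u(t)\,dt\qquad(k\ge0).$$
*The map $u\mapsto\xi_u$ is a homeomorphism from $\mathcal X$ onto $\{\xi:0\le\xi\le2\pi\}$ with the weak-star topology.*

**Theorem C.** *For $u=u_{\alpha,\mu}$ and $n\geq 1$, the following are equivalent:*

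1. *the support of $\mu$ has exactly $n$ points;*
2. *$\xi_u/2\pi$ is the indicator function of a union of $n$ disjoint closed arcs, with lengths in $(0,2\pi)$;*
3. *$u\in\mathcal U_n$.*

*These hold for some $n$ if and only if $\liminf_{r\to\infty}\mathcal E(\mathbb B_r)/r<\infty$.*

Together with [WW], Theorem C recovers the classification in [LW] without inverse scattering. Together with the index formula of [LW], it shows that linear energy growth implies finite index in $\mathcal X$. We do not reprove the index formula or nondegeneracy.

**Theorem D.** *Let $u$ solve (1) with $u=o(|z|^2)$ at infinity. Then one of the following holds:*

- *$u\in\mathcal X+2\pi\mathbb Z$;*
- *after a rotation, $u=\varphi(x)$ with $\varphi'=2\sqrt{c+\sin^2(\varphi/2)}$ for some $c>0$.*

*The growth hypothesis is sharp: there is a solution with $u=xy+O(1+|z|)$.*

Theorems A and D thus list all solutions of subquadratic growth.

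**Corollary E.**

(a) *$\mathcal X$ is homeomorphic to the Hilbert cube, and $\bigcup_n\mathcal U_n$ is dense in it.*

(b) *Every $u\in\mathcal X^\circ$ satisfies $|c_k[u]|\le2\sin(u/2)$ for all $k\ge1$. Equality holds at a point if and only if $u\in\mathcal U_k$ and $u$ is invariant under rotation by $2\pi/k$ about that point.*

For $k=1$, part (b) is Modica's inequality. For $k=2$ it is the sharp Hessian bound
$$(u_{xx}-u_{yy})^2+4u_{xy}^2\le4\sin^2(u/2).$$

### 1.3 Method and credits

We attach to $u$ a sequence of functions $\gamma_n$ and prove $|\gamma_n|\le1$ inductively, using a Liouville lemma. The numbers $\gamma_n(0)$ are then the Schur parameters of a holomorphic self-map of the disc, which determines $\mu$.

Several algebraic ingredients are known. Equation (5) is one half of the classical Bäcklund transformation. The system (8) below is the Ablowitz–Ladik, or Schur, flow [Go, Ne], and it appears for the complex sine-Gordon equation in [BP]. The equation for the angle of the gradient that underlies (7) is familiar from steady Euler flows [HN]. Section 5 follows the idea of Marchenko's rank-one operator method [Ma1]. Theorem A is analogous to his description of limits of reflectionless potentials by measures [Ma2].

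The new point is that boundedness of $u$ alone forces this structure.

## 2. A Liouville lemma and the proof of Theorem D

**Lemma 1.** *Let $w:\mathbb R^2\to\mathbb C$ and $P:\mathbb R^2\to\mathbb R$ be smooth, with*
$$DP=\bar w\,Dw-w\,D\bar w,\qquad 0\le|w|^2-P\le1,\qquad |w|=o(|z|). \tag{6}$$
*Then either $P\le0$ or $P$ is a positive constant.*

*Proof.* Where $w\ne0$, write locally $w=|w|e^{i\theta}$. The first relation in (6) gives
$$(P_x,P_y)=2|w|^2(\theta_y,-\theta_x),\qquad\text{hence}\qquad \operatorname{div}(|w|^{-2}\nabla P)=0. \tag{7}$$
Suppose that $P$ is nonconstant and positive somewhere.

*Step 1. There are a regular value $t>0$ and a radius $r_0$ with*
$$\int_{\{P=t\}\cap\mathbb B_{r_0}}|w|^{-2}|\nabla P|\,ds\ge4\pi .$$

Suppose first that some positive regular level contains a closed curve. Along it, (7) gives $|d\theta/ds|=\frac12|w|^{-2}|\nabla P|\neq0$. So $\theta$ changes monotonically by a nonzero multiple of $2\pi$, and the claim follows.

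Otherwise, choose regular values $0<t_1<t_2$ in the range of $P$. Both levels have unbounded components, so both meet every large circle $\partial\mathbb B_r$. With $\Omega'=\{t_1<P<t_2\}$, the Cauchy–Schwarz inequality gives
$$\int_{\Omega'\cap\partial\mathbb B_r}|\nabla P|^2\ge\frac{(t_2-t_1)^2}{2\pi r}.$$
Since $|w|^2\le t_2+1$ on $\Omega'$, we get $\int_{\Omega'}|w|^{-2}|\nabla P|^2=\infty$. The claim now follows from the coarea formula and Sard's theorem.

*Step 2.* On $\Omega=\{P>t\}$ put $h=\log(P/t)$ and $a=P/|w|^2\in(0,1]$. Then $\operatorname{div}(a\nabla h)=0$. Let
$$\mathcal D(r)=\int_{\Omega\cap\mathbb B_r}a|\nabla h|^2.$$
For almost every $r>r_0$, the divergence theorem gives
$$4\pi\le\int_{\Omega\cap\partial\mathbb B_r}a\,\partial_rh,\qquad 
\mathcal D(r)=\int_{\Omega\cap\partial\mathbb B_r}a\,h\,\partial_rh.$$
Since $a\le 1$, we also have
$$\int_{\Omega\cap\partial\mathbb B_r}a|\partial_rh|\le\big(2\pi r\,\mathcal D'(r)\big)^{1/2}.$$
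It follows that $\mathcal D'\ge8\pi/r$, so $\mathcal D(r)\ge8\pi\log(r/r_0)$.

Since $P\le|w|^2=o(|z|^2)$, there is $r_1>2r_0$ such that $h\le2\log\frac r{2r_0}$ on $\Omega\cap\partial\mathbb B_r$ for all $r\ge r_1$. Hence
$$\mathcal D(r)^2\le8\pi r\,\log^2\!\Big(\frac r{2r_0}\Big)\,\mathcal D'(r)\qquad\text{for a.e. } r\ge r_1.$$
Integrating $\mathcal D'/\mathcal D^2$ over $(r_1,\infty)$ gives $\mathcal D(r_1)\le8\pi\log\frac{r_1}{2r_0}$. This contradicts the lower bound. ∎

**Proof of Theorem D.** Since $|\Delta u|\le1$, the interior gradient estimate on $\mathbb B_{\varepsilon|z|}(z)$, with $\varepsilon$ arbitrarily small, gives $|\nabla u|=o(|z|)$. Put
$$w=\tfrac12Du,\qquad P=|w|^2-\sin^2(u/2).$$
By (1), $D\sin^2(u/2)=2wD\bar w$, so (6) holds.

If $P\equiv c>0$, then $\nabla u$ never vanishes, and it has constant direction by (7). This is the second alternative.

Otherwise $|\nabla u|\le2|\sin(u/2)|$. By Gronwall's inequality along lines, $u$ is constant if it takes a value in $2\pi\mathbb Z$. This gives the first alternative.

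*Sharpness.* On the closure of the quadrant $Q=\{x,y>0\}$, for large $\sigma=x+y$, put
$$h_\pm=xy\pm\sqrt\sigma,\qquad b_\pm=|\nabla h_\pm|^{-2},\qquad V_\pm=h_\pm-b_\pm\sin h_\pm .$$
Here $|\nabla h_\pm|$ is comparable to $\sigma$, and $\nabla^jb_\pm=O(\sigma^{-2-j})$ for $j\le2$. Thus $\Delta(b_\pm\sin h_\pm)=-\sin h_\pm+O(\sigma^{-2})$, and
$$\Delta V_\pm-\sin V_\pm=\mp\tfrac12\sigma^{-3/2}+O(\sigma^{-2}).$$
Fix $L\geq 2$ so large that, for $\sigma\ge L$, $V_+$ is a supersolution, $V_-$ is a subsolution, and $b_\pm\le1$. Choose an integer $m\geq 1$ with $V_-<2\pi m$ on the boundary of $Q\cap\{\sigma>L\}$.

The function $\underline u=\max(V_--2\pi m,0)$, extended by zero, is a weak subsolution on $Q$ and vanishes on $\partial Q$. The function $\overline u=V_+(x+L,y+L)$ is a supersolution, and $\overline u\ge xy+1\ge\underline u$. Both equal $xy+O(1+|z|)$.

Monotone iteration gives a solution on $Q\cap\mathbb B_r$ that lies between them and has boundary values $\underline u$. Reflect it oddly in both axes and let $r\to\infty$ along a subsequence. The limit is the required solution. ∎

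## 3. A hierarchy of Modica inequalities

Fix $u\in\mathcal X^\circ$ and put $\gamma_0=-\cos(u/2)$. Whenever the functions involved are defined, we write
$$\rho_n=1-|\gamma_n|^2,\qquad R_1=\sin(u/2),\qquad R_{n+1}=\rho_nR_n .$$

**Proposition 2.** *There are $d\in\{1,2,\dots,\infty\}$ and smooth functions $\gamma_n$, indexed by the integers $1\le n\le d$, with the following properties. If $n<d$, then $|\gamma_n|<1$ everywhere. If $d<\infty$, then $\gamma_d$ is a constant of modulus one. For $1\le n\le d$,*
$$D\gamma_{n-1}=\rho_{n-1}\gamma_n,\qquad \bar D\gamma_n=-\rho_n\gamma_{n-1}, \tag{8}$$
$$D\log R_n=-\gamma_n\bar\gamma_{n-1}, \tag{9}$$
$$\Delta\log R_n=\rho_n-\rho_{n-1}. \tag{10}$$

*Proof.* We use the following induction hypothesis at level $n$: $|\gamma_k|<1$ for $k<n$, the function $\gamma_n$ is smooth and satisfies (8) and (9), and $w_n=R_n\gamma_n$ is bounded. Note that then $0<R_n\le1$.

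For $n=1$ take $\gamma_1=Du/(2\sin(u/2))$. Equation (1) gives $\bar D\gamma_1=\cos(u/2)(1-|\gamma_1|^2)$. The other two identities are immediate, and $w_1=Du/2$ is bounded.

Assume the hypothesis at level $n$. By (8),
$$\bar D(\gamma_n\bar\gamma_{n-1})=-\rho_n|\gamma_{n-1}|^2+\rho_{n-1}|\gamma_n|^2=\rho_{n-1}-\rho_n,$$
which proves (10). From (8) and (9) we also obtain
$$\bar Dw_n=-R_n\gamma_{n-1},\qquad \Delta w_n=(|\gamma_{n-1}|^2-\rho_{n-1})\,w_n. \tag{11}$$
In particular $D(R_n^2)=2w_nD\bar w_n$. So Lemma 1 applies to $w_n$ and
$$P_n=|w_n|^2-R_n^2=-R_n^2\rho_n .$$

Suppose $P_n\equiv c>0$. By (10), $\ell=-\log R_n$ satisfies $\Delta\ell\ge-\rho_n=ce^{2\ell}$ on $\mathbb R^2$. The function $\log\frac{2r}{\sqrt c\,(r^2-|z|^2)}$ solves the corresponding equation on $\mathbb B_r$ and blows up at the boundary. By comparison, $\ell(0)\le\log\frac2{\sqrt c\,r}$ for every $r$, which is absurd.

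Hence $P_n\le0$. Near a zero of $P_n$ we have $w_n\ne0$, so (7) and the strong maximum principle show that the zero set of $P_n$ is open. There are therefore two cases.

If $P_n\equiv0$, then $|\gamma_n|\equiv1$, and the argument of $\gamma_n$ is constant by (7). We set $d=n$ and stop.

Otherwise $|\gamma_n|<1$ everywhere, and we define $\gamma_{n+1}=D\gamma_n/\rho_n$. Then
$$D\log\rho_n=\gamma_n\bar\gamma_{n-1}-\gamma_{n+1}\bar\gamma_n,$$
which gives (9) at level $n+1$. Next,
$$w_{n+1}=R_nD\gamma_n=Dw_n+w_n\gamma_n\bar\gamma_{n-1}.$$
This is bounded by the interior gradient estimate, because $|w_n|\le1$ and $|\Delta w_n|\le1$. Applying $\bar D$ and using (11), we get
$$\bar Dw_{n+1}=\big[(|\gamma_{n-1}|^2-\rho_{n-1})-|\gamma_{n-1}|^2+(\rho_{n-1}-\rho_n)\big]w_n=-R_{n+1}\gamma_n.$$
By (9) at level $n+1$, this says $\bar D\gamma_{n+1}=-\gamma_n+|\gamma_{n+1}|^2\gamma_n$. So the hypothesis holds at level $n+1$. If the process never stops, set $d=\infty$. ∎

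## 4. The measure attached to a solution

We use two classical theorems; see [Si, §1.3].

**Schur's theorem.** Let $\gamma_1,\gamma_2,\dots$ be an infinite sequence in $\mathbb D$, or a sequence $\gamma_1,\dots,\gamma_d$ with $\gamma_d\in\mathbb T$ and all earlier terms in $\mathbb D$. The relations
$$F_n=\frac{\gamma_n+\lambda F_{n+1}}{1+\bar\gamma_n\lambda F_{n+1}}, \tag{12}$$
with $F_d=\gamma_d$ in the finite case, determine the power series $F_1(\lambda)$. This series converges in $\mathbb D$, and $|F_1|\le1$ there. In the finite case $F_1$ is a Blaschke product of degree $d-1$.

**Herglotz's theorem.** The formula
$$\frac{1+g_\mu(\lambda)}{1-g_\mu(\lambda)}=\int_{\mathbb T}\frac{\zeta+\lambda}{\zeta-\lambda}\,d\mu(\zeta)$$
defines a homeomorphism $\mu\mapsto g_\mu$ from $\operatorname{Prob}(\mathbb T)$ onto the holomorphic maps $g:\mathbb D\to\mathbb D$ with $g(0)=0$, under locally uniform convergence. The support of $\mu$ has exactly $n$ points if and only if $g_\mu$ is a Blaschke product of degree $n$.

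For $0<\alpha<2\pi$ define
$$\Psi_\alpha(g)=\frac1i\log\frac{1-e^{-i\alpha/2}g}{1-e^{i\alpha/2}g}=\sum_{k\ge1}\frac{2\sin(k\alpha/2)}k\,g^k .$$
The function $\alpha+2\Psi_\alpha$ maps $\mathbb D$ conformally onto the strip $\{0<\operatorname{Re}v<2\pi\}$ and sends $0$ to $\alpha$. On $\mathbb T$, its real part is $2\pi$ on the arc $|\arg g|<\alpha/2$ and $0$ on the complementary open arc.

**Proposition 3.** *For each $u\in\mathcal X^\circ$ there is $\mu\in\operatorname{Prob}(\mathbb T)$ with*
$$\psi_u(0,\lambda)=\Psi_{u(0)}(g_\mu(\lambda)).$$
*If $d<\infty$ in Proposition 2, then $\mu$ has finite support.*

*Proof.* We work with formal series in $\lambda$ whose coefficients are smooth functions of $z$. For $1\le n\le d$, comparing powers of $\lambda$ shows that
$$\lambda DF_n=(F_n-\gamma_n)(1+\lambda\bar\gamma_{n-1}F_n) \tag{13}$$
has a unique formal solution. If $d<\infty$, then $F_d=\gamma_d$, because $\gamma_d$ is constant.

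We claim that (12) holds for $n<d$. Put $G=\lambda F_{n+1}$ and $F=(\gamma_n+G)/(1+\bar\gamma_nG)$. By (13) and (8),
$$\lambda DG=(G-\lambda\gamma_{n+1})(1+\bar\gamma_nG),\qquad D\gamma_n=\rho_n\gamma_{n+1},\qquad D\bar\gamma_n=-\rho_n\bar\gamma_{n-1}.$$
Therefore
$$\lambda DF=\frac{\rho_n\big[(G-\lambda\gamma_{n+1})+\lambda\gamma_{n+1}+\lambda\bar\gamma_{n-1}FG\big]}{1+\bar\gamma_nG}=(F-\gamma_n)(1+\lambda\bar\gamma_{n-1}F).$$
By uniqueness $F=F_n$, as claimed.

Put $g=\lambda F_1$. By Proposition 2 and the two classical theorems, $g(0,\cdot)=g_\mu$ for some $\mu$, which has finite support if $d<\infty$.

It remains to show that $\psi=\Psi_u(g)$ solves (5). Let $q=1+2\gamma_0g+g^2$. At $\alpha=u$, the definition of $\Psi_\alpha$ gives
$$\partial_g\Psi=\frac{2R_1}q,\qquad 1+\partial_\alpha\Psi=\frac{1+\gamma_0g}q,\qquad \sin\Psi=\frac{2R_1g(1+\gamma_0g)}q .$$
We have $Du=2R_1\gamma_1$, and (13) gives $\lambda Dg=(g-\lambda\gamma_1)(1+\gamma_0g)$. Hence
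$$\lambda D(u+\psi)=\frac{2R_1}q\big[\lambda Dg+\lambda\gamma_1(1+\gamma_0g)\big]=\sin\psi .\qquad∎$$

**Lemma 4.** *A solution of (1) is determined by the numbers $c_k[u](0)$, $k\ge0$.*

*Proof.* These numbers determine all $D^ku(0)$, and so all $\bar D^ku(0)$ by conjugation. For $j,k\geq1$ we have $D^j\bar D^ku=D^{j-1}\bar D^{k-1}\sin u$. By induction on the order, all derivatives at $0$ are determined. Since $u$ is real-analytic, this determines $u$. ∎

## 5. The determinant formula

Every pair satisfying (2) has the form (4), with the unitary operator $Z=Be^{i\alpha\Pi/2}$.

**Proposition 5.** *For every pair satisfying (2), formula (3) defines a solution $u\in\mathcal X^\circ$. It satisfies $u(0)=\alpha$ and $\psi_u(0,\cdot)=\Psi_\alpha(g_\mu)$, where $\mu$ is the spectral measure of $Z^*$ at $e$.*

*Proof.* *Step 1: $S=XY^{-1}$ is unitary.* The operator $M=-\frac14(zC+\bar zC^*)$ is self-adjoint and block off-diagonal. Write $e^M=\cosh M\,(I+\tanh M)$. Here $\cosh M$ is block diagonal and invertible, while $\tanh M$ is block off-diagonal with norm less than one. Hence $X$ and $Y$ are invertible.

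With $\mathcal J=\operatorname{diag}(I,-I)$ we have $e^M\mathcal Je^M=\mathcal J$. Thus $X^*X=Y^*Y$, and $S$ is unitary.

*Step 2: a rank-one operator.* Since $C$ commutes with $C^*$,
$$DX=-\tfrac12BY,\quad DY=-\tfrac12AX,\quad \bar DX=-\tfrac12A^*Y,\quad \bar DY=-\tfrac12B^*X. \tag{14}$$
Put $N=SAS-B$. From (14),
$$DS=\tfrac12N,\qquad \bar DS=\tfrac12(SB^*S-A^*)=-\tfrac12SN^*S,$$
and consequently
$$DN=\tfrac12(SAN+NAS),\qquad \bar DN=\tfrac12(SB^*N+NB^*S).$$
Along each ray from $0$, $N$ therefore solves a linear equation $\dot N=L_1N+NL_2$. So $N(z)=G_1(z)(A-B)G_2(z)$, where $G_1,G_2$ are invertible and smooth in operator norm.

It follows that $N$ has rank exactly one everywhere and is smooth in trace norm. Integrating $DS$ and $\bar DS$ along rays shows that $S-I$ is trace class and smooth in trace norm. Thus (3) defines a smooth real function $u$, with $u(0)=\alpha$.

*Step 3: the range of $u$ and the equation.* The unitary operator $W=B^*SAS=I+B^*N$ has determinant $e^{i\alpha}(\det S)^2=e^{iu}$. Since $W-I$ has rank exactly one, it equals $e^{iu}-1$ times a rank-one orthogonal projection, and $e^{iu}\ne1$. By continuity, $0<u<2\pi$.

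Differentiating the determinant gives $iDu=\operatorname{tr}(S^{-1}N)$. Applying $\bar D$, we obtain
$$i\Delta u=\operatorname{tr}\big(\tfrac12N^*N+B^*N\big)=\tfrac12|e^{iu}-1|^2+e^{iu}-1=i\sin u .$$

*Step 4: the series $\psi_u$.* Put
$$\tilde A=AS,\qquad \tilde B=S^{-1}B,\qquad E=\tilde A-\tilde B=S^{-1}N.$$
Then $D\tilde A=\frac12\tilde AE$, $D\tilde B=-\frac12E\tilde B$ and $iDu=\operatorname{tr}E$.

For $|\lambda|<1$ let $\mathcal R_A=(I-\lambda\tilde A)^{-1}$ and $\mathcal R_B=(I-\lambda\tilde B)^{-1}$. Define $\psi$, vanishing at $\lambda=0$, by
$$e^{i\psi}=\det\big[(I-\lambda\tilde B)\mathcal R_A\big].$$
Since $E$ has rank one,
$$e^{i\psi}=1+\lambda\operatorname{tr}(E\mathcal R_A),\qquad e^{-i\psi}=1-\lambda\operatorname{tr}(E\mathcal R_B).$$
So $2i\sin\psi=\lambda\operatorname{tr}\big(E(\mathcal R_A+\mathcal R_B)\big)$. On the other hand,
$$iD\psi=\lambda\operatorname{tr}\big(\mathcal R_AD\tilde A-\mathcal R_BD\tilde B\big)=\tfrac12\operatorname{tr}\big(E(\mathcal R_A+\mathcal R_B)\big)-\operatorname{tr}E .$$
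Hence $\psi$ solves (5), and its Taylor series in $\lambda$ is $\psi_u$.

At $z=0$ we have $\tilde A=A$ and $\tilde B=B$. By (4),
$$\det\big[(I-\lambda Z)^{-1}(I-\lambda A)\big]=1-(e^{i\alpha/2}-1)\int\frac{\lambda\,d\mu(\zeta)}{\zeta-\lambda}=\frac{1-e^{i\alpha/2}g_\mu}{1-g_\mu}.$$
The same formula holds for $B$, with $-\alpha$ in place of $\alpha$. Taking the quotient gives $\psi_u(0,\cdot)=\Psi_\alpha(g_\mu)$. ∎

**Proof of Theorems A and B.** By Proposition 5, $u_{\alpha,\mu}$ belongs to $\mathcal X^\circ$ and determines $(\alpha,\mu)$. By Propositions 3 and 5 and Lemma 4, every element of $\mathcal X^\circ$ has this form. So the map in Theorem A is a bijection.

The correspondence
$$(\alpha,\mu)\mapsto v=\alpha+2\Psi_\alpha(g_\mu)$$
is a bijection onto the holomorphic maps $v:\mathbb D\to\{0<\operatorname{Re}v<2\pi\}$ with $v(0)$ real. By the Poisson representation of bounded harmonic functions, these maps are exactly the series
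$$v=\hat\xi(0)+2\sum_{k\ge1}\hat\xi(k)\lambda^k,\qquad 0\le\xi\le2\pi,\quad \xi\not\equiv0,\ \xi\not\equiv2\pi.$$
For $u=u_{\alpha,\mu}$ we have $v=u(0)+2\psi_u(0,\cdot)$, so $c_k[u](0)=\hat\xi(k)$. The constant solutions $0$ and $2\pi$ correspond to the two excluded functions $\xi$.

Thus the map in Theorem B is a bijection. It is continuous, because each $c_k$ is a differential polynomial. Since $\mathcal X$ is compact, it is a homeomorphism.

Finally, $\Psi_\alpha'(0)\ne0$, so $\alpha$ and the Taylor coefficients of $g_\mu$ depend continuously on the coefficients of $v$, and conversely. Hence $(\alpha,\mu)\mapsto\xi$ is a homeomorphism onto its image. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem C

### 6.1 Equivalence of conditions 1 and 2

A Blaschke product of degree $n$ is an $n$-fold covering of $\mathbb T$. So under condition 1, $\xi_u/2\pi$ is the indicator of the set $\{|\arg g_\mu|\le\alpha/2\}$, which consists of $n$ disjoint arcs.

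Conversely, suppose condition 2 holds with arcs $[a_j,b_j]$. Summing the Fourier series gives
$$e^{i\psi_u(0,\lambda)}=\prod_j\frac{1-\lambda e^{-ib_j}}{1-\lambda e^{-ia_j}}.$$
So $g_\mu$ is rational. Since $\xi_u$ takes only the values $0$ and $2\pi$, we have $|g_\mu|=1$ on $\mathbb T$. Thus $g_\mu$ is a finite Blaschke product, and its degree is $n$ by the first part.

### 6.2 Equivalence of conditions 1 and 3

We begin with a matrix computation. Let $K=\operatorname{diag}(e^{-i\theta_j})$ be an $n\times n$ matrix, with the $\theta_j$ distinct modulo $\pi$. Let $G_0$ be Hermitian, and put
$$V=(I-iG_0)(I+iG_0)^{-1},\qquad A=V^{-1}K,\qquad B=KV. \tag{15}$$
Then
$$A-B=2i(I-iG_0)^{-1}(G_0K+KG_0)(I+iG_0)^{-1}.$$
Condition (2) says that $A-B$ has rank one. This holds exactly when the Hermitian matrix with entries $(G_0)_{jl}\cos\frac{\theta_j-\theta_l}2$ has rank one, that is, when
$$(G_0)_{jl}=\pm\frac{\beta_j\bar\beta_l}{\cos\frac{\theta_j-\theta_l}2}\qquad\text{for some }\beta\in\mathbb C^n\setminus\{0\}. \tag{16}$$

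Assume (16), and put $H=\frac14(zK+\bar zK^*)$. By (14),
$$VY-X=e^{H}(V-I),\qquad VY+X=e^{-H}(V+I).$$
Hence $G=e^HG_0e^H$ equals $i(VY-X)(VY+X)^{-1}$, so that
$$I+iG=2X(VY+X)^{-1},\qquad I-iG=2VY(VY+X)^{-1}.$$
Since $(\det V)^2=\det B/\det A=e^{-i\alpha}$, the solution (3) satisfies
$$e^{iu}=\Big(\frac{\det(I+iG)}{\det(I-iG)}\Big)^2 .$$
Cauchy's determinant formula gives
$$\det\Big(\sec\frac{\theta_j-\theta_l}2\Big)_{j,l\in J}=\prod_{j,l\in J,\ j<l}\Big(-\tan^2\frac{\theta_j-\theta_l}2\Big).$$
Expanding in principal minors, we find $\det(I+iG)=\tau_0\pm i\tau_1$. Here $e^{\eta_j^0}=|\beta_j|^2$, and the indices with $\beta_j=0$ are omitted. If $m$ indices remain, then
$$u=U_m\ \text{ for the plus sign in (16)},\qquad u=2\pi-U_m\ \text{ for the minus sign}.$$
In both cases $u\in\mathcal U_m$. Indeed, the substitution
$$\theta_1\to\theta_1+\pi,\qquad \eta_1\to-\eta_1,\qquad \eta_j\to\eta_j+\log\tan^2\frac{\theta_1-\theta_j}2\quad(j>1)$$
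sends $(\tau_0,\tau_1)$ to $e^{-\eta_1}(\tau_1,\tau_0)$, and hence sends $U_m$ to $2\pi-U_m$.

**Claim (a).** *If $u_{\alpha,\mu}\in\mathcal U_n$, then $\mu$ is supported on at most $n$ points.*

By the computation above, every $U_n$ arises from a pair of $n\times n$ matrices. By Proposition 5, $\mu$ is then a spectral measure of an $n\times n$ matrix.

**Claim (b).** *If the support of $\mu$ has $n$ points, then $u_{\alpha,\mu}\in\mathcal U_m$ for some $m\le n$.*

It suffices to put the pair (4) into the form (15).

On $e^\perp$ we have $A=B=Z$, and no eigenvector of $Z$ in $L^2(\mu)$ is orthogonal to $e=1$. So no eigenvector of $A$ or of $B$ is orthogonal to $e$.

Next, $A$ and $B$ have no common eigenvalue. Indeed, if $Ap=kp$ and $Bp'=kp'$, then $\langle(B^*A-I)p,p'\rangle=0$. This forces $p\perp e$ or $p'\perp e$.

We deduce that the eigenvalues of $BA$ are simple. If $k^2$ were a multiple eigenvalue, it would have an eigenvector $p\perp e$, and then $B^2p=k^2p$. Since $p$ is not an eigenvector of $B$, both $k$ and $-k$ would be eigenvalues of $B$. The same argument for $AB$, which is similar to $BA$, would make them eigenvalues of $A$. This is a contradiction.

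Choose an orthonormal eigenbasis of $BA$ and square roots $k_j$ of its eigenvalues. Then
$$\sum_{\varepsilon\in\{\pm1\}^n}\varepsilon_1\cdots\varepsilon_n\det\big(\operatorname{diag}(\varepsilon_jk_j)+A\big)=2^nk_1\cdots k_n\ne0 .$$
So some diagonal square root $K$ of $BA$ makes $K+A$ invertible. Its angles $\theta_j$ are distinct modulo $\pi$, because the eigenvalues of $BA$ are simple. The unitary matrix $V=KA^{-1}$ does not have the eigenvalue $-1$, and (15) holds with $G_0=i(V-I)(V+I)^{-1}$. This proves (b).

The sets $\mathcal U_n$ are pairwise disjoint, since $U_n$ has exactly $2n$ ends [LW]. Claims (a) and (b) therefore give the equivalence of conditions 1 and 3.

### 6.3 Energy growth

First let $u=U_n$. At each point, the term $T_J$ with $J=\{j:\eta_j>0\}$ is at least $c\,e^{\min_j|\eta_j|}$ times every other term. Hence
$$\sin(u/2)=\frac{2\tau_0\tau_1}{\tau_0^2+\tau_1^2}\le C\sum_je^{-|\eta_j|}.$$
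By Modica's inequality, the energy density is at most $4\sin^2(u/2)$. Thus $\mathcal E(\mathbb B_r)=O(r)$.

Conversely, let $u\in\mathcal X^\circ$ satisfy $\liminf_{r\to\infty}\mathcal E(\mathbb B_r)/r<\infty$. Modica's monotonicity formula [Mo2] states that, for a bounded entire solution, $\mathcal E(\mathbb B_r(p))/r$ is nondecreasing in $r$ for every $p$. So there is $\Lambda$ with $\mathcal E(\mathbb B_r)\le\Lambda r$ for all $r$. By Proposition 3, it suffices to prove $d<\infty$.

*Step 1. There is $\kappa>0$ such that the mean of $-\log R_1$ over $\mathbb B_r$ is at least $\kappa r$ for all large $r$.*

Let $\Sigma=\{\pi/2\le u\le3\pi/2\}$. The bound $|\nabla u|\le2$ and monotonicity give a constant $\delta>0$ with $\mathcal E(\mathbb B_s(p))\ge\delta s$ for all $p\in\Sigma$ and $s\ge1$.

Fix an integer $m>3\Lambda/\delta$. For $s\geq 1$, divide the square $[-2ms,2ms]^2\subset\mathbb B_{3ms}$ into $m^2$ squares of side $4s$. If $\Sigma$ came within distance $s$ of every centre, we would have $m^2\delta s\le3m\Lambda s$, which is false. So there is a disc $\mathbb B_s(p)\subset\mathbb B_{3ms}\setminus\Sigma$.

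On this disc, one of the functions $f=u$ or $f=2\pi-u$ takes values in $(0,\pi/2)$, and it satisfies $\Delta f\ge f/4$. In coordinates centred at $p$, the maximum principle gives
$$f\le\frac\pi2\cdot\frac{\cosh(x/2)+\cosh(y/2)}{\cosh(s/3)} .$$
Hence $-\log R_1\ge s/12-\log\pi$ on $\mathbb B_{s/2}(p)$. This disc occupies a fixed fraction of $\mathbb B_{3ms}$, and $-\log R_1\ge0$ everywhere. Step 1 follows.

*Step 2.* For an integer $n\le d$ put $L_n=-\sum_{k=1}^n\log R_k$. Since $R_k\le R_1$, we have $L_n\ge-n\log R_1$. By (10),
$$\Delta L_n=\rho_0-\rho_n\le\rho_0=\tfrac12(1-\cos u).$$
So the mean of $L_n$ over $\partial\mathbb B_r$ has derivative at most $\Lambda/(4\pi)$ in $r$. Its mean over $\mathbb B_r$ is therefore at most $L_n(0)+\Lambda r/(4\pi)$.

Comparing with Step 1 and letting $r\to\infty$ gives $n\kappa\le\Lambda/(4\pi)$. Hence $d<\infty$. ∎

## 7. Proof of Corollary E

(a) The map $\xi\mapsto(2^{-k}\hat\xi(k))_{k\geq0}$ identifies $\{0\le\xi\le2\pi\}$ with an infinite-dimensional compact convex subset of $\ell^2$. By Keller's theorem [Ke], every such set is homeomorphic to the Hilbert cube. Theorem B transfers this to $\mathcal X$, and also shows that $\mathcal X^\circ$ is dense in $\mathcal X$. Finitely supported measures are dense in $\operatorname{Prob}(\mathbb T)$, so Theorems A and C give the density of $\bigcup_n\mathcal U_n$.

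(b) By translation it suffices to work at $0$. Put $\alpha=u(0)$, which is the mean of $\xi_u$. Choose $t_0$ with
$$|c_k[u](0)|=\frac1{2\pi}\int\xi_u(t)\cos k(t-t_0)\,dt .$$
Let $\xi^*$ be $2\pi$ times the indicator of $\{\cos k(t-t_0)\ge\cos(\alpha/2)\}$. It also has mean $\alpha$, and so
$$2\sin\frac\alpha2-|c_k[u](0)|=\frac1{2\pi}\int(\xi^*-\xi_u)\Big(\cos k(t-t_0)-\cos\frac\alpha2\Big)dt .$$
The integrand is nonnegative. This proves the inequality, with equality exactly when $\xi_u=\xi^*$.

The functions of the form $\xi^*$ are precisely those in condition 2 of Theorem C that have $k$ arcs and period $2\pi/k$. Finally, (5) shows that replacing $u(z)$ by $u(e^{-i\beta}z)$ replaces $\xi_u(t)$ by $\xi_u(t-\beta)$. The equality statement now follows from Theorems B and C. ∎
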